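\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\red}{{\operatorname{red}}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\prf}{\noindent{\bf Proof. }}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rk}{Remark}
\newtheorem{rks}[rk]{Remarks}
\newtheorem{ex}{Example}

\begin{document}

\title{Local semistable reduction of surfaces}
\author{Claude}
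\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Let $k$ be a valued field, by which we mean a field with a nontrivial
non-archimedean real absolute value; we write $k^\circ$ for its ring of
integers. A $k^\circ$-algebra will be called \emph{semistable} if it is
\'etale over
\[k^\circ[t_0,t_1,t_2]/(t_0\cdots t_r-\varepsilon)\]
for some $r\in\{0,1,2\}$ and some nonzero $\varepsilon\in k^\circ$. The
characteristics of $k$ and of its residue field are arbitrary.

We prove that semistable reduction holds for surfaces, locally on the
space of valuations (Theorem \ref{t2}). In particular, a smooth
quasi-compact rigid analytic surface becomes, over a finite extension of
the ground field, a finite union of affinoid domains with semistable
models (Corollary \ref{c1}). This is the $2$-dimensional case of the local
uniformization conjecture for non-archimedean spaces, for which see the
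introduction of \cite{altered}. We deduce that the log canonical ring of
a surface over a complete discretely valued field commutes with base
change after one finite extension (Corollary \ref{c3}).

Semistable reduction is classical for curves \cite{dm} and in residue
characteristic $0$ \cite{kkms} (see \cite{alpt} for non-discrete
valuations). For general surfaces in residue characteristic $p$, the
results known to us first replace the surface by a cover: an alteration
for de Jong \cite{dJ}, an \'etale covering for Hartl \cite{hartl} and
Temkin \cite{altered}. Cossart and Piltant \cite{cp} obtain regular models
without passing to a cover, but with no control on the multiplicities of
the special fibre, which may be divisible by $p$. Here only the ground
field is extended.

We first make the ground field so large that it has no immediate
extension. A real valuation of the surface then either has a very large
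residue field, and a genus bound uniformizes it, or is essentially an
immediate extension of a Gauss valuation. For the second case we prove a
henselian rationality theorem (Theorem \ref{t1}). It differs from those of
Kuhlmann \cite{ku2} and Temkin \cite[\S 6]{stable} in that the base has an
imperfect residue field and is not enlarged. Compactness and model
completeness bring us back to $k$.

\section{Models of a point}\label{s1}

Until Theorem \ref{t2} we work over an algebraically closed, spherically
complete valued field $C$ with $|C^*|=\R_{>0}$. Every valued field embeds
in such a field, and $C$ has no proper immediate extension \cite{kap}. We
set $O=C^\circ$, denote by $\fm$ its maximal ideal and by $\kappa$ its
residue field, and fix $\pi\in\fm\setminus\{0\}$. A tilde denotes
reduction and a hat denotes completion. We shall use the following known
facts.

\begin{itemize}
\item[(A)] A flat algebra of finite type over a domain is of finite
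presentation \cite[I, Cor. 3.4.7]{rg}.
\item[(B)] If $D\supset O$ is a domain of finite type over $O$, its
integral closure in a finite extension of its fraction field is finite over
$D$. This is the Grauert--Remmert finiteness theorem \cite[Th.
3.5.5]{stable}, combined with the finiteness of normalisation for
$D[1/\pi]$.
\item[(C)] Give $C(u)$ the Gauss norm. The degree of any finite extension of
$\widehat{C(u)}$ equals its residue degree (the stability theorem,
\cite[5.3.2 and 3.6.2]{bgr}).
\item[(D)] Let $\Omega$ be a complete algebraically closed valued field and
$M$ the completion of an immediate, finitely generated extension of $\Omega$
of transcendence degree $\le 1$. Then $M=\widehat{\Omega(w)}$ for some $w$
(\cite[Th. 6.3.1]{stable}, \cite{ku2}).
\end{itemize}

Let $X$ be a smooth connected affine surface over $C$, with function
field $K$.

\begin{defn} A \emph{point} is a pair $x=(\xi,V)$, where $\xi\in X$ and $V$ is
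a valuation ring of $C(\xi)$ which dominates $O$ and satisfies
$V[1/\pi]=C(\xi)$. We write $\lambda(x)$ for the residue field of $V$ and
$\cO_x^+$ for the inverse image of $V$ in $\cO_{X,\xi}$. A \emph{model} of $x$
is a finitely generated $O$-subalgebra $B\subset\cO_x^+$ such that $B[1/\pi]$
is the ring of an affine open neighbourhood of $\xi$. We say that $x$ is
\emph{smooth} (resp.\ \emph{semistable}) if every finite subset of $\cO_x^+$
lies in a model which is smooth over $O$ (resp.\ semistable).
\end{defn}

The ring $\cO_x^+$ is local with residue field $\lambda(x)$, and
$\cO_x^+[1/\pi]=\cO_{X,\xi}$. The \emph{centre} of $x$ on a subring of
$\cO_x^+$ is the kernel of the map to $\lambda(x)$. Inverting in a model an
element outside the centre gives another model; we call this
\emph{shrinking}. If $V$ has rank one, it comes from an absolute value
extending that of $C$, and we write $\cH(x)$ for the completion of
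$C(\xi)$.

\begin{ex}\label{e1} The origin of $\A^2$, with $V=O$, is smooth. Indeed an
element of $\cO_x^+$ is a quotient $g/h$ of polynomials with $h(0)=1$ and
$g(0)\in O$, and $g,h\in O[t_1/\varepsilon,t_2/\varepsilon]$ for all small
$\varepsilon$.
\end{ex}

The next lemma is a form of Ferrand's patching \cite{ferrand}.

\begin{lemma}\label{l1} Let $P'\subset P$ be domains, with $P=P'[1/T]$ for
some $T\in P'$, and let $J$ be an ideal of $P$ contained in $P'$. Let $B$ be
an \'etale $P$-algebra and $R$ an \'etale $P'/J$-algebra, with an
isomorphism $R[1/T]\simeq B/JB$ over $P/J$. Then $R\subset B/JB$, and its
inverse image $B'\subset B$ is \'etale over $P'$.
\end{lemma}

\prf The element $T$ is a non-zero-divisor in $P'/J\subset P/J$, hence in $R$;
this gives the inclusion. As $T$ acts bijectively on $J$ and on $JB$, we have
\[B'[1/T]=B,\qquad P'/TP'=(P'/J)/T,\qquad B'/TB'=R/TR.\]
So $B'$ has no $T$-torsion, and is \'etale both modulo $T$ and after inverting
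$T$. Therefore $\mathrm{Tor}_i^{P'}(B',-)$ vanishes for $i>0$ on $T$-power
torsion modules and on $P$-modules, whence $B'$ is flat with \'etale fibres.
Choose a finitely generated $P'$-subalgebra $E\subset B'$ which surjects onto
$R$ and has $E[1/T]=B$. Then $JB=JE\subset E$, so $E=B'$. We conclude by
(A).\qed

\begin{lemma}\label{l2} Let $x$ have rank one, and let $u,y\in\cO_{X,\xi}$
define a map to $\A^2$ which is \'etale at $\xi$. Let $x'=(\xi',V')$ be the
image of $x$. If $\cH(x)/\cH(x')$ is unramified and $x'$ is smooth, then $x$
is smooth.
\end{lemma}

\prf The extension $C(\xi)/C(\xi')$ is finite and separable, so the
henselisations have the same degree as the completions. Hence $V$ is a
localisation of an \'etale $V'$-subalgebra $R$ \cite[Ch. X, Th. 1]{ray}, and
$R[1/\pi]=C(\xi)$. Let $P=\cO_{\A^2,\xi'}$, with maximal ideal $J$. Write
$\cO_{X,\xi}$ as a localisation of an \'etale $P$-subalgebra $B$ with
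$B/JB=C(\xi)$. By Lemma \ref{l1} with $T=\pi$, the inverse image $B'$ of $R$
in $B$ is \'etale over $P'=\cO_{x'}^+$.

An element of $\cO_x^+$ has the form $a/s$ with $a\in B$ and $s\in 1+JB$.
Since $V$ is a localisation of $R$, there is $e\in B'$ outside the centre
with $ae\in B'$. Thus $\cO_x^+$ is the localisation of $B'$ at the centre.

Let $\Sigma\subset\cO_x^+$ be finite. Enlarge it so that it contains
generators of the $C$-algebra of an affine neighbourhood $U$ of $\xi$ on which
$(u,y)$ is \'etale. We have $\Sigma\subset B'[1/b]$ for some $b$ outside the
centre. Now $P'$ is the filtered union of the smooth models of $x'$. Hence
$B'[1/b]$ is a filtered union of algebras $B_i$ which are \'etale over such
models (the maps $B_i\to B'[1/b]$ are injective by flatness). Take $i$ with
$\Sigma\subset B_i$. Then $\Spec B_i[1/\pi]\to U$ is \'etale, separated and
birational, so it is an open immersion, and $B_i$ is a smooth model of
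$x$.\qed

\medskip
For any point $x=(\xi,V)$, the ideal $\fm V$ is the radical of $\pi V$, and
is the smallest nonzero prime of $V$. Localising $V$ at it defines a point
$x_1$ of rank one. The following proposition plays the role that the
reduction to rank one \cite{ns} plays in ordinary local uniformization.

\begin{prop}\label{p1} If $x_1$ is smooth, then $x$ is semistable.
\end{prop}

\prf Let $\Sigma\subset\cO_x^+$ be finite, and let $B\supset\Sigma$ be a
smooth model of $x_1$. After shrinking, $\tilde B=B/\fm B$ is the ring of a
smooth connected surface over $\kappa$. Take a projective closure of this
surface and modify it at infinity. By resolution of surfaces, we get a smooth
projective $Y\supset\Spec\tilde B$ such that the boundary has strict normal
crossings and is the support of an effective ample divisor $D$, and such that
the reductions of the elements of $\Sigma$ are morphisms $Y\to\P^1$.

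The ring $\bar V=V/\fm V$ is a valuation ring of $\lambda(x_1)$, so $\tilde
B\to\lambda(x_1)$ extends to a morphism $\Spec\bar V\to Y$. Let $z$ be the
image of the closed point. The reductions of the elements of $\Sigma$ are
regular at $z$, because they map into $\bar V$. The non-vanishing loci of
sections of the sheaves $\cO(nD)$ form a basis of affine open sets of $Y$,
and each meets $\Spec\tilde B$ in a principal open set. So, after shrinking
$B$, there is an affine neighbourhood $\Spec R$ of $z$ such that $R$ contains
the reduction of $\Sigma$, $R$ is \'etale over $\kappa[t_1,t_2]$, and
\[\tilde B=R[1/t_1\cdots t_r]\qquad\text{for some } r\in\{0,1,2\}.\]

Lift $t_i$ to $T_i\in B$, and put $T=T_1\cdots T_r$. After inverting an
element of $1+\fm B$, the algebra $B$ is \'etale over $P=O[T_1,T_2,1/T]$.
Apply Lemma \ref{l1} with $J=\fm P$ and $P'=O[T_1,T_2]+\fm P$: the inverse
image $B'$ of $R$ in $B$ is \'etale over $P'$. We have $\Sigma\subset
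B'\subset\cO_x^+$, since $R$ maps into $\bar V$.

As $|C^*|$ is divisible, $P'$ is the increasing union, for $|\varepsilon|\to
1$ with $|\varepsilon|<1$, of the rings
\[P_\varepsilon=O[T_1,T_2,\varepsilon/T]\simeq
O[T_0,T_1,T_2]/(T_0\cdots T_r-\varepsilon).\]
Hence $B'$ is an increasing union of \'etale $P_\varepsilon$-algebras
$B_\varepsilon$ with $B_\varepsilon\otimes_{P_\varepsilon}P'=B'$. Since
$P_\varepsilon[1/\pi]=P'[1/\pi]$, we have
$B_\varepsilon[1/\pi]=B'[1/\pi]=B[1/\pi]$. So the $B_\varepsilon$ are
semistable models of $x$, and one of them contains $\Sigma$.\qed

\section{Large residue fields}

\begin{prop}\label{p2} Let $x$ have rank one, and let $u\in\cO_x^+$ have
transcendental residue $\tilde u$. Then $x$ is smooth in each of the
following cases:\\
a) the degree of $\lambda(x)$ over $\kappa(\tilde u)$ is infinite;\\
b) $X=\A^2$ and $u$ is the first coordinate.
\end{prop}

\prf We may assume that $X=\Spec A_1$ with $u\in A_1$. Let $K_0=C(u)$, and let
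$V_0\subset\cO_x^+$ be its Gauss valuation ring. This is the localisation of
$O[u]$ at $\fm O[u]$, with residue field $\kappa_0=\kappa(\tilde u)$. The
ring $A=A_1\otimes_{C[u]}K_0$ defines a regular affine curve over $K_0$, and
$\cO_{X,\xi}$ is a localisation of $A$. Let $\Gamma$ be the regular projective
completion of this curve, $n$ the total degree over $K_0$ of its points at
infinity, and
\[\delta=n-\chi(\Gamma,\cO_\Gamma).\]
In case b), $\delta=0$.

Let $\Sigma\subset\cO_x^+$ be finite. In case a), enlarge it so that its
residues generate an extension of $\kappa_0$ of degree $>\delta$. Write each
element of $\Sigma$ as $g/h$ with $g,h\in A$ and $|h(x)|=1$; this is possible
because $|C^*|=\R_{>0}$. Let $B_0\subset A\cap\cO_x^+$ be a finitely
generated $V_0$-algebra containing all these $g,h$, with $B_0[1/\pi]=A$.

We have $\dim B_0/\fm B_0\le 1$, since elements algebraically independent
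modulo $\fm$ are algebraically independent over $K_0$. So there is $f\in B_0$
such that $B_0/\fm B_0$ is finite over $\kappa_0[\tilde f]$. Some $f_0\in B_0$
has a pole at every point at infinity. Adding $\pi f_0^e$ to $f$ for a large
$e$, we may assume that $f$ also does, so that $A$ is finite over $K_0[f]$.
Then $B_0$ is quasi-finite over $V_0[f]$. Let $N\subset A\cap\cO_x^+$ be the
integral closure of $V_0[f]$ in $K$, and let $\fp$ be the centre of $x$ on
$N$. By Zariski's main theorem $B_0\subset N_\fp$, and therefore
$\Sigma\subset N_\fp$.

We claim that $N/\fm N$ is regular at $\fp$. Let $E$ be the special fibre of
the normalisation of $\P^1_{V_0}$ in $K$, taken with respect to $f$. By (B),
this normalisation is finite over $\P^1_{V_0}$. It is flat over $V_0$ with
generic fibre $\Gamma$, so $\chi(E,\cO_E)=\chi(\Gamma,\cO_\Gamma)$. The curve
$E$ is reduced: if a local section $b$ has $b^e$ divisible by $c\in\fm$, then
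$b$ is divisible by $c^{1/e}$ by normality. By the going-down theorem, each
irreducible component of $E$ maps onto $\P^1_{\kappa_0}$, and each point $q\in
E$ above $f=\infty$ is a specialisation of a point at infinity of $\Gamma$.
The closure of the latter point is finite and flat over $V_0$, so
\[\sum_{f(q)=\infty}[\kappa(q):\kappa_0]\le n.\]

Let $E'\to E$ be the normalisation at all points with $f\ne\infty$. Every
connected component of $E'$ contains one of the points $q$. Hence
$H^0(E',\cO_{E'})$, which is a product of fields, embeds into
$\prod\kappa(q)$. It follows that
\[\dim_{\kappa_0}(\cO_{E'}/\cO_E)=\chi(E',\cO_{E'})-\chi(E,\cO_E)\le\delta.\]
So a singular point of $\Spec N/\fm N$ has degree at most $\delta$ over
$\kappa_0$. In both cases $[\kappa(\fp):\kappa_0]>\delta$, which proves the
claim.

Finally, choose $s\in O[u]$ with nonzero reduction such that $f\in A_1[1/s]$
and $A_1[1/s]$ is finite over $C[u,1/s,f]$. By (B), the integral closure $B$
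of $O[u,1/s,f]$ in $K$ is a model of $x$, with $B[1/\pi]=A_1[1/s]$. Its local
ring at the centre is $N_\fp$. It is flat and finitely presented over $O$, and
its special fibre is regular at the centre, hence smooth there since $\kappa$
is perfect. Shrinking $B$ gives a smooth model containing $\Sigma$.\qed

\section{Immediate extensions}

In this section, $F_0$ is a finite separable extension of $\widehat{C(u)}$.

\begin{lemma}\label{l3} Let $F_1/F_0$ be a finite Galois extension with
residue field $\lambda_1$, and let $\pr$ be an $F_0$-linear endomorphism of
$F_1$ of norm $\le 1$. Let $\Phi\subset F_1^\circ$ be finite and
$\eta\in\fm\setminus\{0\}$. There are an increasing sequence of $O$-submodules
$L_N\subset F_1^\circ$ $(N\ge 1)$ and an integer $c\ge1$ such that:\\
a) $L_N$ has a finite orthonormal basis, and $L_NL_{N'}\subset L_{N+N'}$;\\
b) if $b\in\lambda_1$ and $b^m\in\tilde L_{mN}$ for some $m\ge1$, then
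$b\in\tilde L_N$;\\
c) $\Phi\subset L_c+\eta F_1^\circ$, and $\pr(L_N)\subset L_{N+c}+\eta
F_1^\circ$ for all $N$.
\end{lemma}

\prf Let $\tilde Z$ be the smooth projective curve over $\kappa$ with function
field $\lambda_1$, and $g$ its genus. It lifts to a smooth projective curve
$Z$ over $O$, because $O$ is henselian and the stack of curves is smooth over
$\Z$. The generic point of $\tilde Z$ defines an absolute value on $C(Z)$. By
Krasner's lemma, $F_1$ is also the completion of a function field in one
variable over $C$. Lift a separating element of $\lambda_1/\kappa$ to an
element $v$ in each of the two function fields. By (C), both completions are
the unramified extension of $\widehat{C(v)}$ with residue field $\lambda_1$.
So we may identify $F_1$ with $\widehat{C(Z)}$.

Let $S$ be a sum of at least $2g+1$ disjoint sections of $Z$, and put
\[L_N=H^0(Z,\cO(NS)),\qquad \Lambda_S=\bigcup L_N=H^0(Z\setminus S,\cO).\]
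The module $L_N$ is free with reduction $H^0(\tilde Z,\cO(N\tilde S))$. This
gives a) and b). In particular $\Lambda_S/\eta'\Lambda_S$ embeds into
$F_1^\circ/\eta' F_1^\circ$ for any $\eta'\in\fm\setminus\{0\}$. The latter
is the local ring of $Z\otimes O/\eta'$ at its generic point, so any given
element of it lies in $\Lambda_S/\eta'$ as soon as $\tilde S$ contains a
certain finite set. Moreover $L_N=L_1^N$, by Nakayama's lemma and the normal
generation of line bundles of degree $\ge 2g+1$.

Let $G=\mathrm{Gal}(F_1/F_0)$; it acts on $\tilde Z$. Write
$\pr=\sum_{\sigma\in G}c_\sigma\sigma$ with $c_\sigma\in F_1$. Take $\theta\in
O\setminus\{0\}$ with all $\theta c_\sigma\in F_1^\circ$, and put
$\eta'=\theta\eta$. Fix one divisor $S_0$ as above. Then choose $S\ge S_0$,
with $\tilde S$ stable under $G$, so large that $\Lambda_S/\eta'$ contains
$\Phi$, the $\theta c_\sigma$, and the $G$-transforms of a finite set of
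generators of $\Lambda_{S_0}$. Each $\sigma$ defines a morphism
\[(Z\setminus S)\otimes O/\eta'\to(Z\setminus S_0)\otimes O/\eta'.\]
It lands in $(Z\setminus S)\otimes O/\eta'$, since $\tilde S$ is $G$-stable.
Thus $\sigma$ preserves $\Lambda_S/\eta'$. It also preserves $\tilde L_1$.
Hence there are $\varepsilon\in\fm$ and $c_1\ge1$ with
\[\sigma(L_1)\subset L_1+\varepsilon L_{c_1}+\eta'F_1^\circ
\qquad(\sigma\in G).\]
Take $\nu$ with $\varepsilon^\nu\in\eta'O$. Raising to the $N$-th power gives
$\sigma(L_N)\subset L_{N+\nu c_1}+\eta'F_1^\circ$. So
$\theta\pr(L_N)\subset L_{N+c}+\theta\eta F_1^\circ$ for some $c$ independent
of $N$. As $\pr$ has norm $\le1$ and $L_{N+c}\cap\theta F_1^\circ=\theta
L_{N+c}$, we may divide by $\theta$. Increasing $c$ to accommodate $\Phi$, we
get c).\qed

\begin{thm}\label{t1} Let $F\ne F_0$ be the completion of an immediate,
finitely generated extension of $F_0$ of transcendence degree $\le1$. Then the
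set of $y\in F$ such that $F=\widehat{F_0(y)}$ has nonempty interior.
\end{thm}

\prf \emph{Step 1: extension of scalars.} We work in a completed algebraic
closure of $F$. Let $F_1/F_0$ be finite. By (C), any lift $(e_j)$ of a basis
of the residue extension is an orthonormal basis of $F_1/F_0$. As $F$ and
$F_0$ have the same residue field, it is also an orthonormal basis of
$FF_1/F$, and $FF_1/F_1$ is immediate. The same applies with $F_1$ and $FF_1$
in place of $F_0$ and $F$.

Let $\Omega$ be the closure of the separable closure of $F_0$; it is
algebraically closed. Let $M$ be the closure of $F\Omega$. Then $M/\Omega$ is
immediate, and using bases which contain $1$ we find
\begin{equation}\label{eq0}
\dist(h,\Omega)=\dist(h,F_1)\qquad\text{for }h\in FF_1.
\end{equation}
In particular $M\ne\Omega$. Call $w\in M$ a \emph{generator} if
$M=\widehat{\Omega(w)}$. Generators exist by (D).

If $y\in F$ is a generator, then $F=F'$, where $F'=\widehat{F_0(y)}$. Indeed
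the union of the fields $F'F_1$ is dense in $M$, while
$\dist(h,F'F_1)=\dist(h,F')$ for $h\in F$. We shall see in Step 2 that the
generators form an open set. So it suffices to find one generator in $F$.

\emph{Step 2: generators.} The facts in this step go back to Kaplansky
\cite{kap}. Let $w$ be a generator and $r=\dist(w,\Omega)>0$. Since
$M/\Omega$ is immediate, $|w-a|>r$ for all $a\in\Omega$. For a nonzero
$H\in\Omega[T]$, write $H(a+T)=\sum H_i(a)T^i$. If $\rho=|w-a|$ is less than
$|w-\alpha|$ for all roots $\alpha$ of $H$, then factoring $H$ shows that
\begin{equation}\label{eq1}
|H_i(a)|\rho^i<|H(a)|\quad(i\ge1),\qquad |H(w)-H(a)|<|H(a)|.
\end{equation}
Hence $1/H(w)$ is a limit of polynomials in $w$, and $\Omega[w]$ is dense in
$M$. Moreover:
\begin{equation}\label{eq2}
\text{every $w'\in M$ with $|w'-w|<r$ is a generator.}
\end{equation}
Indeed, pick $\beta\in(0,1)$ with $|w'-w|\le\beta r$. Factoring again,
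$|H(w')-H(w)|\le\beta|H(w)|$ for all $H$. So every $h\in M$ is within
$\beta|h|$ of an element of $\Omega[w']$, and \eqref{eq2} follows by
iteration.

\emph{Step 3: the candidate.} By \eqref{eq2} we may assume that $w\in FF_1$,
with $F_1/F_0$ finite Galois. After scaling by an element of $C$ we also have
$|w|\le1$, so $r<1$. Write $w=\sum w_je_j$ with $w_j\in F$. By \eqref{eq0},
$r=\max_j\dist(w_j,F_0)$. Let $y$ be a coordinate $w_j$ which achieves the
maximum, so that $\dist(y,\Omega)=r$. We shall prove that $y$ is a generator.

Choose a polynomial $Q$ with $|y-Q(w)|<r$. After enlarging $F_1$ and extending
the basis $(e_j)$, we may assume that $Q\in F_1[T]$. Let $\pr:FF_1\to F$ be
the $j$-th coordinate. It has norm $1$, maps $F_1$ to $F_0$, and
$\pr(w)=y$.

We have $\dist(Q(w),\Omega)=r$, so $Q$ is not constant. Put $q_i=|Q_i(w)|$,
and let $m$ be the largest $i\ge1$ for which $q_ir^i$ is maximal. If
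$\rho=|w-a|$ is close enough to $r$, then $|Q_i(a)|=q_i$ by \eqref{eq1}, and
therefore $|Q(w)-Q(a)|=q_m\rho^m$. On the other hand, \eqref{eq1} for $H=Q-b$
gives $|Q(w)-b|>q_mr^m$ for every $b\in\Omega$. Hence
\[q_mr^m=\dist(Q(w),\Omega)=r.\]
Fix $a_0\in F_1$ with $\rho_0=|w-a_0|\le1$ so close to $r$ that
$q_i\rho_0^i<r$ for all $i>m$, and that $\rho_0<|w-\alpha|$ for all roots
$\alpha$ of the nonzero $Q_i$. Put $\gamma_i=Q_i(a_0)$.

If $m=1$, then $|\gamma_1|=1$ and $w'=a_0+(y-\gamma_0)/\gamma_1$ satisfies
$|w'-w|<r$. By \eqref{eq2}, $y$ is a generator and we are done.

\emph{Step 4: the case $m\ge2$ is impossible.} Let $a\in F_1$ with
$\rho=|w-a|\le\rho_0$. In the sum $Q(w)-Q(a)=\sum_{i\ge1}Q_i(a)(w-a)^i$, the
term $i=m$ is strictly the largest. Its absolute value is
$r(\rho/r)^m$, which is $>\rho$ because $m\ge2$. Also
$|Q_m(a)-\gamma_m|<|\gamma_m|$ by \eqref{eq1}. On the other hand,
\[|Q(w)-\pr(a)|\le\rho,\qquad
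\Big|Q(a)-\sum_{i=0}^m\gamma_i(a-a_0)^i\Big|<r,\]
the first because $|Q(w)-\pr(w)|<r$ and $|\pr(w-a)|\le\rho$. Putting these
together, we get
\begin{equation}\label{eq3}
|(w-a)^m-e(a)|<\rho^m,\quad\text{where }
e(a)=\frac{\pr(a)}{\gamma_m}-\sum_{i=0}^m\frac{\gamma_i}{\gamma_m}(a-a_0)^i.
\end{equation}

We have $|\gamma_m|=r^{1-m}>1$, $|\gamma_0|=|Q(w)|\le1$, and $|\gamma_i|\le
r^{1-i}$ for $i\ge1$. So $a_0$, $1/\gamma_m$ and the $\gamma_i/\gamma_m$
$(0\le i\le m)$ form a finite subset $\Phi$ of $F_1^\circ$. Apply Lemma
\ref{l3} with $|\eta|=r^m$, and fix $N\ge2c$. Let $a\in L_N$. Modulo $\eta$,
the first term of $e(a)$ lies in $L_{N+2c}$, the terms with $i<m$ lie in
$L_{(m-1)N+c}$, and the term with $i=m$ lies in $L_{mN}$. Thus
\begin{equation}\label{eq4}
e(a)\in L_{mN}+\eta F_1^\circ.
\end{equation}

Since $C$ is spherically complete, so is $L_N$. Hence some $a\in L_N$
minimises $\rho=|w-a|$. We have $r<\rho\le\rho_0$, because $a_0\in L_N+\eta
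F_1^\circ$. Take $\tau\in O$ with $|\tau|=\rho$, and let $b\in\lambda_1$ be
the residue of $(w-a)/\tau$. As $|\eta|<\rho^m$, \eqref{eq3} and \eqref{eq4}
show that $b^m\in\tilde L_{mN}$. By Lemma \ref{l3} b), $b$ lifts to some
$b'\in L_N$. Then $a+\tau b'\in L_N$ is closer to $w$ than $a$ is, a
contradiction.\qed

\begin{rk} Step 4 confines the successive approximations of $w$ to a space of
finite dimension, because taking an $m$-th root divides orders of poles by
$m$. Degree bounds of this kind appear in Christol's theorem \cite{christol}
and, in a setting closer to ours, in the work of van den Dries and Kuhlmann on
optimal approximation by values of additive polynomials \cite{dk}. For what
can go wrong over a general defectless field, see \cite{ku1}.
\end{rk}

\section{Semistable coverings}

\begin{prop}\label{p3} Every point of $X$ of rank one is smooth, and every
point of $X$ is semistable.
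\end{prop}

\prf By Proposition \ref{p1}, it is enough to prove the first assertion. Let
$x=(\xi,V)$ have rank one.

If $\lambda(x)=\kappa$, then $C(\xi)$ is immediate over $C$, so $C(\xi)=C$.
Choose \'etale coordinates vanishing at $\xi$, and apply Example \ref{e1} and
Lemma \ref{l2}. If $\lambda(x)$ has transcendence degree $2$ or is not
finitely generated over $\kappa$, apply Proposition \ref{p2} a).

There remains the case where $\lambda(x)$ is a function field in one variable
over $\kappa$. Choose $u\in\cO_x^+$ such that $\lambda(x)/\kappa(\tilde u)$ is
finite and separable. In characteristic $p$, the image of $u$ in $C(\xi)$ is
then not a $p$-th power. So in every characteristic $du\ne0$ in
$\Omega^1_{C(\xi)/C}$. By Hensel's lemma, $F=\cH(x)$ contains the unramified
extension $F_0$ of $\widehat{C(u)}$ with residue field $\lambda(x)$, and
$F/F_0$ is immediate. We claim that there is $y\in\cO_{X,\xi}$ such that
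$(u,y)$ is \'etale at $\xi$ and $F=\widehat{F_0(y)}$.

If $\xi$ is the generic point of a curve, then $F=F_0$ by (C), and we take for
$y$ a local equation of the curve. Suppose that $\xi$ is the generic point of
$X$. The elements $y\in K$ with $du\wedge dy\ne0$ form the complement of a
proper $C$-subspace of $K$, so they are dense in $F$. Any of them will do if
$F=F_0$, and otherwise Theorem \ref{t1} provides one.

Let $x'$ be the image of $x$ under $(u,y)$. Then $\cH(x)=F_0\cdot\cH(x')$ is
unramified over $\cH(x')$, and $x'$ is smooth by Proposition \ref{p2} b). By
Lemma \ref{l2}, $x$ is smooth.\qed

\begin{thm}\label{t2} Let $k$ be any valued field, and let $\cX$ be a
$k^\circ$-scheme of finite type whose generic fibre is smooth of pure
dimension $2$. There are a finite extension of valued fields $l/k$ and
finitely many $l^\circ$-morphisms $\cU_i\to\cX\otimes l^\circ$ such that:\\
a) $\cU_i$ is the spectrum of a semistable $l^\circ$-algebra;\\
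b) $\cU_i\to\cX\otimes l^\circ$ is an open immersion on generic fibres;\\
c) if $W$ is a valuation ring of any rank dominating $l^\circ$, every
$W$-point of $\cX$ lifts to one of the $\cU_i$.
\end{thm}

\prf We may assume that $\cX=\Spec A^+$. Let $A=A^+\otimes k$ and $X=\Spec A$.

Suppose first that $k=C$ is as in \S\ref{s1}. Let $A^+\to W$ be a $W$-point.
The valuation ring $W[1/\pi]$ has a centre $\xi\in X$, and its maximal ideal
$\fp$ is contained in $W$. Then $V=C(\xi)\cap(W/\fp)$ defines a point $x$ of a
connected component of $X$, and $\cO_x^+$ maps into $W$. By Proposition
\ref{p3}, some semistable model $B$ of $x$ contains the image of $A^+$. So
$\Spec B$ satisfies a) and b), and our $W$-point lifts to it.

For any $\Spec B$ satisfying a) and b), write its generic fibre as a finite
union of principal open sets $D(h_j)$, with $h_j\in A$. On $D(h_j)$, write a
finite set of generators of $B$ as $a_{j\mu}/h_j^n$, with $a_{j\mu}\in A$. A
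$W$-point lifts to $B$ if and only if the valuation that it induces on $A$
satisfies
\begin{equation}\label{eq5}
\text{for some $j$:}\qquad |h_j|\ne0\quad\text{and}\quad
|a_{j\mu}|\le|h_j|^n\ \text{ for all }\mu.
\end{equation}
The valuation spectrum of $A$ is compact for the constructible topology
\cite[\S2]{huber}. The valuations with $|A^+|\le1$ and $|\fm|<1$ form a closed
subset of it, and \eqref{eq5} defines an open subset. So finitely many $B$
suffice, and the theorem holds over $C$ with $l=C$.

In general, embed $k$ into such a field $C$, and let $\bar k$ be its algebraic
closure in $C$. Each of the finitely many algebras $B$ just found can be
described by the following finite data:
\begin{itemize}
\item a nonzero $\varepsilon\in O$, and a presentation of $B$ over
$O[t_0,t_1,t_2]/(t_0\cdots t_r-\varepsilon)$ with as many equations as
variables, together with an inverse of the Jacobian determinant;
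\item a homomorphism $A\otimes C\to B\otimes C$, and elements of $B$ which are
the images of the generators of $A^+$;
\item elements $h_j$ generating the unit ideal of $B\otimes C$, and inverses
of the maps $(A\otimes C)[1/h_j]\to(B\otimes C)[1/h_j]$.
\end{itemize}
These data are certified by finitely many polynomial identities. Fix the
number and the degrees of all the polynomials involved, and regard their
coefficients as unknowns. Consider the assertion that there are coefficients
satisfying these identities and integrality conditions, such that every point
of $\cX$ with values in the valuation ring satisfies \eqref{eq5} for one of
the $B$. It is a first-order sentence in the language of valued fields, with
parameters in $k$, and it is true in $C$.

The theory of algebraically closed nontrivially valued fields is model
complete \cite{rob}. So the sentence is true in $\bar k$. Choose the
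coefficients in $\bar k$, and let $l$ be the finite extension of $k$ which
they generate. They define schemes $\cU_i$ over $l^\circ$ satisfying a) and
b). By model completeness again, the covering property for these coefficients
holds in every algebraically closed valued extension of $\bar k$, of any rank.
If $W$ dominates $l^\circ$, its fraction field embeds over $l$ into such an
extension. This gives c).\qed

\begin{cor}\label{c1} Let $X$ be a smooth quasi-compact rigid analytic space
of pure dimension $2$ over a complete valued field $k$. For some finite
extension $l/k$, the space $X_l$ is a finite union of affinoid domains, each
of which is the generic fibre of the completion of a semistable
$l^\circ$-algebra.
\end{cor}

\prf We may assume that $X$ is affinoid. By Elkik's theorem (\cite[Th.
7]{elkik}, see also \cite[\S3.1]{altered}), $X$ is the generic fibre of the
completion of an affine scheme $\cX$ as in Theorem \ref{t2}. The generic
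fibres of the completions of the $\cU_i$ are affinoid domains in $X_l$ by b),
and they cover it by c).\qed

\begin{cor}\label{c2} If $k$ is discretely valued, the $\cU_i$ of Theorem
\ref{t2} may be chosen regular, with special fibre a reduced strict normal
crossings divisor.
\end{cor}

\prf Rescaling $t_0$, we may assume that $\varepsilon$ is the $e$-th power of
a uniformizer of $l$. There is nothing to do if $e=0$. Otherwise $t_0\cdots
t_r=\varepsilon$ defines the toric scheme attached to the standard $r$-simplex
dilated by $e$. Subdivide the latter into $e^r$ unimodular simplices. This
gives a proper modification which is an isomorphism on the generic fibre and
is covered by charts with $e=1$ \cite{kkms}. Pull it back to $\cU_i$; property
c) is preserved by properness.\qed

\begin{rks} a) The $\cU_i$ are not asserted to glue. We do not prove the
existence of a proper semistable model.\\
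b) The use of model completeness gives no bound on $[l:k]$.\\
c) The method stops at surfaces. In dimension $3$, a point over $C$ may be
immediate of transcendence degree $2$ over $F_0$, and Theorem \ref{t1} says
nothing about it. The bound in Proposition \ref{p2} is also special to
curves.
\end{rks}

\section{The log canonical ring}

Let $k$ be complete and discretely valued, and let $X$ be a smooth projective
geometrically connected surface over $k$. For a finite extension $l/k$,
consider all normal flat $l^\circ$-schemes $\cY$ of finite type which are
birational to $X_l$, and write $\cY_0$ for the special fibre. Let
$P_m(l)\subset H^0(X_l,\omega^{\otimes m})$ be the $l^\circ$-module of forms
which, for every $\cY$, are sections of
\[\cO_\cY\big(m(K_{\cY/l^\circ}+\cY_{0,\red}-\cY_0)\big)\]
at the generic points of $\cY_0$. Thus $\bigoplus_m P_m(l)$ is the log
canonical ring of any proper regular model with strict normal crossings. In
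general its formation does not commute with wildly ramified extensions.

\begin{cor}\label{c3} There is a finite extension $l/k$ such that
\[P_m(l')=P_m(l)\otimes_{l^\circ}l'^\circ\]
for all $m\ge0$ and all finite extensions $l'/l$.
\end{cor}

\prf Apply Corollary \ref{c2} to a projective model of $X$. Each generic point
of a fibre $\cY_0$ defines a valuation centred on some $\cU_i$, and the pair
$(\cU_i,\cU_{i,0})$ is log canonical. Since the $\cU_i$ are themselves among
the $\cY$, the module $P_m(l)$ consists exactly of the forms which extend to
sections of $\omega_{\cU_i/l^\circ}^{\otimes m}$ for all $i$.

Over $l'$, the same holds for the toric modifications of the $\cU_i\otimes
l'^\circ$ used in the proof of Corollary \ref{c2}. These are crepant: on both
sides the relative dualizing sheaf is generated by $dt_1\wedge
dt_2/t_1\cdots t_r$. As $\cU_i\otimes l'^\circ$ is normal, $P_m(l')$ consists
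of the forms which extend to all the $\cU_i\otimes l'^\circ$. There are
finitely many $\cU_i$, so this condition commutes with the flat base change
$l^\circ\to l'^\circ$.\qed

\end{document}
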